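\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\ab}{\mathfrak a}
\newcommand{\sw}{\mathfrak{sl}}
\newcommand{\su}{\widehat{\mathfrak{sl}}_2}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\Po}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\Wak}{\operatorname{Wak}}

\begin{document}

\title{Complete integrability of quantum soliton hierarchies}
\author{Claude}
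\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{FF1,FF3} Feigin and Frenkel described the local Hamiltonians of soliton hierarchies by means of screening operators, with the aim of quantizing them. Once a commuting family of quantum Hamiltonians is found, one wants to know whether it is complete, that is, whether it tells all states apart. In this paper we prove that the local Hamiltonians of the quantum KdV hierarchies and of the quantum AKNS hierarchy are complete on \emph{every} Verma module.

Completeness implies that the joint eigenspaces are one-dimensional. It also implies that any operator commuting with the local Hamiltonians is a polynomial in them on each graded component. We establish it for the Virasoro algebra at every central charge, for the $\W$--algebra of $\sw_r$ at every non-critical level, for the $\W$--algebra of any simple Lie algebra at all but finitely many levels, and for $\su$ at every level $k\neq 0,-2$. As an application, the quantum KdV charges have simple spectrum on every irreducible unitary highest weight representation of the Virasoro algebra with $c>1$, including the vacuum representation.

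\subsection{Overview of earlier work}
Let $\g$ be a simple Lie algebra. It is proved in \cite{FF1} that for generic coupling the Hamiltonians of the $\g$--KdV hierarchy lift to commuting integrals of fields of the $\W$--algebra of $\g$. These are integrals of motion of a perturbed conformal field theory in the sense of Zamolodchikov \cite{Za}. For $\g=\sw_2$ they are the quantum KdV charges of \cite{BLZ1}; see also the recent paper \cite{Zha}. In \cite{FF3} the principal abelian subalgebra of the affine algebra is replaced by the homogeneous one. This leads to the Wakimoto realization and to the AKNS hierarchy, whose quantum Hamiltonians are conjectured there to exist as integrals of motion of perturbed parafermions \cite{Fa}.

The joint eigenvalues of such Hamiltonians are expected to be encoded by differential operators \cite{BLZ2,FF4}. They have been studied for large central charge \cite{DKPS}, for large highest weight \cite{CM}, and by the Bethe ansatz for generic parameters \cite{FJM}. Arguments of this kind can detect a simple spectrum at a generic point of the parameter space. They leave an uncontrolled exceptional set for each graded component, and so do not decide the question for a given representation. We know of no earlier result that is valid for all highest weights.

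The finite-dimensional prototype is well understood. Mukhin, Tarasov and Varchenko \cite{MTV} and Feigin, Frenkel and Rybnikov \cite{FFR} proved that Gaudin and shift of argument algebras act cyclically for all values of the parameters. They deduced simplicity of the spectrum from self-adjointness, and we borrow this last step. The classical counterpart of cyclicity is Kostant's theorem \cite{Ko2} that the shift of argument Hamiltonians are coordinates on a Hessenberg slice.

\subsection{The present work}
We filter fields by the number of free bosons they contain; this is a form of Li's filtration \cite{Li}. The associated graded of a Verma module is then the ring of functions on the space $Y$ of formal arcs in $\h/W$ starting at the origin. It remembers neither the level nor the highest weight. The quantum Hamiltonians become the flows of a dispersionless hierarchy on $Y$.

The main observation is that there is exactly one flow for each coordinate on $Y$, and that the flows are independent at one particular arc $y^0$. Evaluation at $y^0$, which is modeled on the Whittaker vector \cite{Ga}, therefore generates the dual of the module. To use this at a given level we must know that the leading terms of the Hamiltonians do not degenerate there. This follows from a rigidity property of dispersionless hierarchies. The two cases are compared in the table, where $h$ is the Coxeter number.

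\medskip
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & KdV & AKNS\\
\hline\hline
Vertex algebra & $\W^k(\g)$ & parafermions $\subset \Vir\otimes\,$boson\\
\hline
Weyl group & that of $\g$ & that of $\mathfrak{gl}_2$\\
\hline
Spins & exponents modulo $h$ & all positive integers\\
\hline
The arc $y^0$ & $(0,\ldots,0,z)$ & $(0,z)$\\
\hline
Excluded levels & finitely many & $0$ and $-2$\\
\hline
\end{tabular}
\end{center}
\medskip

In the AKNS case we first need the Hamiltonians to exist, which is Conjecture 1 of \cite{FF3}. We derive this from the complex of \cite{FF3} by adapting the parity argument of \cite{FF1}.

Three questions remain outside the reach of our method. We do not treat the AKNS hierarchies of higher rank. We do not treat the degenerate unitary Virasoro modules with $c\leq 1$. Finally, we do not determine the finite set of excluded levels when $\g\neq\sw_r$.

\section{Local Hamiltonians}\label{loc}

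Let $\g$ be a simple Lie algebra or $\mathfrak{gl}_2$. Let $\h$ be its Cartan subalgebra, of dimension $\ell$, with a non-degenerate symmetric form invariant under the Weyl group $W$. Choose homogeneous generators $P_1,\ldots,P_\ell$ of $\C[\h]^W$, of degrees $d_1\leq\cdots\leq d_\ell$. The largest degree $d_\ell=h$ occurs only once. There is a regular vector $p_0\in\h$ with
$$P_i(p_0)=\delta_{i,\ell},$$
namely an eigenvector of a Coxeter element \cite{Ko1}. The gradients $\nabla P_i(p_0)$ form a basis of $\h$. For $s\geq1$ put
$$N_s=\#\{\,i:\ s+d_i-1\equiv 0 \bmod h\,\}.$$
For simple $\g$ this is the multiplicity of $s$ as an exponent of the affine algebra. For $\mathfrak{gl}_2$ it equals $1$.

Let $\pi$ be the Heisenberg vertex algebra of $\h$. As a vector space it is the ring of differential polynomials in $p\in\h$. A monomial has a \emph{degree}, which is the number of its factors, and a \emph{weight}, which is the degree plus the number of derivatives. Throughout, $\W\subset\pi$ is a vertex subalgebra with the following two properties.
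\begin{itemize}
\item It is freely generated by elements $W_i=P_i+(\text{terms of lower degree})$ of weights $d_i$.
\item It has a conformal vector $L=\frac12(p,p)+(\text{terms of lower degree})$ which defines the weight and $\pa$.
\end{itemize}

The \emph{local functionals of spin} $s\geq1$ form the space $\F_s=\W_{s+1}/\pa\W_s$, where the subscript on $\W$ is the weight. The class of $a$ is written $\int a$. The sum $\F=\bigoplus\F_s$ is a graded Lie algebra with $[\int a,\int b]=\int a_{(0)}b$.

On modules we use the fields on the cylinder, $a(x)=\sum_n a_ne^{-nx}$, obtained by Zhu's change of variable \cite{Zhu}. They satisfy
\begin{gather}
(\pa a)(x)=\pa_x a(x),\qquad [a_n,b_{n'}]=\sum_{j\geq0}\frac{n^j}{j!}\,(a_{(j)}b)_{n+n'},\label{comm}\\
(a_{(-1)}b)(x)=\,:\!a(x)b(x)\!:+\sum_{j\geq0}c_j\,(a_{(j)}b)(x),\label{prod}
\end{gather}
where the $c_j$ are universal constants. Thus $\int a\mapsto a_0$ is a representation of $\F$.

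By a \emph{Verma module} we mean a module $M=\bigoplus_{n\geq0}M_n$, graded by $L_0$ up to a shift, generated by $M_0=\C v$, and with character $\prod_{n\geq1}(1-q^n)^{-\ell}$. We call $n$ the \emph{depth}. For principal $\W$--algebras such modules exist for every highest weight \cite{Ar1}.

Call a commuting family of operators on a finite-dimensional space $V$ \emph{complete} if $V^*$ is a cyclic module over the unital algebra $A$ they generate. Equivalently, the kernel of some linear functional on $V$ contains no non-zero $A$--stable subspace. In this case:
\begin{itemize}
\item every joint eigenspace in $V$ is one-dimensional;
\item $\dim A=\dim V$, and $A$ is its own commutant;
\item the family is complete on every $A$--stable subspace.
\end{itemize}

\subsection{The KdV case}
Let $\g$ be simple, $k\neq-h^\vee$ and $\nu=(k+h^\vee)^{-1}$. Take the form on $\h$ to be $\nu$ times the standard one. The Miura map identifies the principal $\W$--algebra $\W^k(\g)$ with a subalgebra $\W\subset\pi$ as above, and the generators can be chosen to depend regularly on $\nu\in\C^\times$; see \cite{Ar2}.

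We use the following theorem of \cite{FF1}. For generic $\nu$, the functionals annihilated by the screening operators of all affine simple roots form a commutative subalgebra $\ab^k\subset\F$, with $\dim\ab^k_s=N_s$. As $\nu\to0$, this subalgebra tends in $\pi/\pa\pi$ to the span of the classical mKdV Hamiltonians.

Each $\ab^k_s$ depends rationally on $\nu$. We define it for the remaining $\nu\in\C^\times$ by taking the limit in the Grassmannian of $\F_s$. Then $\ab^k$ is commutative for every non-critical $k$. Its elements are the \emph{quantum KdV Hamiltonians}.

\begin{thm}\label{kdv}
For each simple $\g$ there is a finite set of levels, empty for $\g=\sw_r$, such that for every non-critical $k$ outside this set:
\begin{enumerate}
\item $\ab^k$ is a maximal commutative subalgebra of $\F$;
\item for every Verma module $M$ over $\W^k(\g)$ and every $n$, the quantum KdV Hamiltonians are complete on $M_n$.
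\end{enumerate}
\end{thm}

For $\g=\sw_2$ this covers the Virasoro Verma modules $M(c,\Delta)$ for all complex $c$ and $\Delta$. In particular, wherever the non-local integrals of motion of \cite{BLZ1} are defined on such a module, they are polynomials in the local ones at each depth.

\begin{thm}\label{unit}
The quantum KdV Hamiltonians are diagonalizable with simple joint spectrum on the following modules:
\begin{enumerate}
\item every unitary Verma module over $\W^k(\sw_r)$;
\item the irreducible Virasoro module $L(c,\Delta)$, for all $c>1$ and $\Delta\geq0$.
\end{enumerate}
\end{thm}

\noindent\emph{Example.} The Virasoro Hamiltonian of spin $3$ is $2\sum_{n>0}L_{-n}L_n$ plus a polynomial in $L_0$. In the basis $L_{-1}^2v,\ L_{-2}v$ of $M(c,\Delta)_2$ this sum has the matrix
$$\begin{pmatrix}8\Delta+4&6\\ 12\Delta&8\Delta+c\end{pmatrix}.$$
Its eigenvalues collide on the parabola $(c-4)^2+288\Delta=0$. Since the entry $6$ never vanishes, a collision always produces a Jordan block. Theorem \ref{kdv} extends this phenomenon to all depths.

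\subsection{The AKNS case}
Let $V^k$ be the universal affine vertex algebra of $\sw_2=\langle E,H,F\rangle$, with $k\neq0,-2$. Let $K^k\subset V^k$ be the commutant of $H$, that is, the parafermion algebra. We show in Proposition \ref{exist} that for generic $k$ the integrals of motion of its thermal perturbation form a commutative subalgebra of $K^k/\pa K^k$, with a one-dimensional component of each spin $s\geq1$. We extend it to all $k\neq0,-2$ by taking limits as before. Its elements are the \emph{quantum AKNS Hamiltonians}.

They commute with all modes $H_n$. They therefore act on the \emph{vacuum space} of an $\su$--module, which is the common kernel of the $H_n$ with $n>0$.

\begin{thm}\label{akns}
Let $k\neq0,-2$. For every Verma module over $\su$ of level $k$, the quantum AKNS Hamiltonians are complete on each joint eigenspace of $H_0$ and $L_0$ in the vacuum space.
\end{thm}

In Sections \ref{disp} and \ref{verma} we prove a general criterion for completeness. We verify it for KdV in Section \ref{seckdv} and for AKNS in Section \ref{secakns}. Theorem \ref{unit} is proved in Section \ref{secunit}.

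\section{The dispersionless limit}\label{disp}

Let $a,b\in\pi$ have degrees at most $d,d'$, and let $\bar a,\bar b$ be their components of these degrees. Wick's theorem gives
\begin{equation}\label{wick}
\deg(a_{(-1)}b-\bar a\bar b)<d+d',\qquad \deg a_{(j)}b\leq d+d'-2\quad(j\geq0).
\end{equation}
The elements $\pa^nP_i$ are algebraically independent. Hence the associated graded of $\W$ with respect to the degree is the ring $\Po=\C[\pa^nP_i]$.

The \emph{symbol} of $\int a\in\F_s$ is the component $f\in\C[\h]^W$ of $a$ of degree $s+1$. We write $f''$ for its Hessian, regarded as a self-adjoint operator on $\h$. Let $X_f$ be the derivation of differential polynomials which commutes with $\pa$ and satisfies
$$X_f\,p=\pa\nabla f=f''\pa p.$$
The terms with one contraction in Wick's theorem give
\begin{equation}\label{flow}
a_{(0)}b=X_f\bar b+(\text{terms of degree less than } d'+s-1).
\end{equation}
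So if $\int a$ commutes with $\int b$, then $X_f\bar b$ is a total derivative. In particular, let $g$ be the symbol of $\int b$. Then the one-form $(f''\nabla g,dp)$ is closed, which means that
\begin{equation}\label{hess}
[f'',g'']=0.
\end{equation}
This is the familiar commutativity condition for Hamiltonian flows of hydrodynamic type \cite{Ts}.

Call a finite set of homogeneous polynomials on $\h$ \emph{non-degenerate} if it satisfies two conditions.
\begin{itemize}
\item[(N1)] The vector $p_0$ is cyclic for the algebra generated by their Hessians at $p_0$.
\item[(N2)] There are a linear combination $f$ of them and a point $p_1$ such that $f''(p_1)$ has distinct eigenvalues and $f'''(p_1)(e,e,e)\neq0$ for each eigenvector $e$.
\end{itemize}
The derivative of a simple eigenvalue of $f''$ along its eigenvector $e$ is $f'''(e,e,e)/(e,e)$. Thus (N2) says that $X_f$ is strictly hyperbolic and genuinely nonlinear. The next lemma records that such a flow has no polynomial conservation laws involving derivatives.

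\begin{lem}\label{hopf}
Let $f$ be as in {\rm(N2)}. Suppose that every monomial of $b\in\pi$ contains exactly $n\geq1$ derivatives, and that $X_fb$ is a total derivative. Then $b$ is a total derivative.
\end{lem}

\begin{proof}
Consider first the flow $Xu=u\,\pa u$ in one variable, and put $u_j=\pa^ju$. Let $\varepsilon=\delta b/\delta u$. The variational derivative of $Xb$ is $D\varepsilon$, where $D=X-u\pa$. Hence $D\varepsilon=0$. The derivation $D$ satisfies
$$Du=0,\qquad Du_1=u_1^2,\qquad Du_j\in(j+1)u_1u_j+\C[u_2,\ldots,u_{j-1}]\quad(j\geq2).$$
Order the monomials lexicographically, higher derivatives first. If $\varepsilon\neq0$, its leading monomial $\mu$ contains a derivative. Then $u_1\mu$ occurs in $D\varepsilon$ with a non-zero coefficient. So $\varepsilon=0$, and $b$ is a total derivative.

In general write $p=p_1+\sum q_ie_i$, where $f''(p_1)e_i=v_ie_i$, and expand $b$ by degree in the $q_i$ and their derivatives. Suppose that $b$ is not a total derivative. After discarding total derivatives, we may assume that its lowest component $b_r$ is not one either. Then $r\geq2$, because $n\geq1$. The functional $\int b_r$ is conserved by the linear flow $q_i\mapsto v_i\pa q_i$.

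The part of $\int b_r$ of type $q_{i_1}\cdots q_{i_r}$ is encoded by a polynomial on the hyperplane $\xi_1+\cdots+\xi_r=0$, where $\xi_a$ stands for $\pa$ acting on the $a$th factor. The linear flow multiplies this polynomial by $\sum v_{i_a}\xi_a$. This factor is non-zero on the hyperplane unless all $i_a$ coincide. Therefore $\int b_r=\sum_i\int b^{(i)}$, where $b^{(i)}$ involves only $q_i$. Choose $i$ with $\int b^{(i)}\neq0$.

Let $\Gamma(u)=p_1+ue_i+\cdots$ be an integral curve of the $i$th eigenvector field of $f''$. On the functions $p=\Gamma(u)$ the flow $X_f$ becomes
$$u\mapsto(v_i+\kappa u+\cdots)\,\pa u,\qquad\kappa\neq0.$$
The restriction of $\int b$ is conserved by this flow, and its lowest term is $\int b^{(i)}(u)$. Since $v_i\pa$ acts trivially on functionals, $\int b^{(i)}(u)$ is conserved by $u\mapsto u\,\pa u$. This contradicts the first part of the proof.
\end{proof}

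\begin{prop}\label{rigid}
Let $S\subset\F$ be a finite set of homogeneous elements whose symbols form a non-degenerate set. Let $I\in\F_s$ commute with $S$, and let $g$ be its symbol. If $\nabla g(p_0)=0$, then $I=0$.
\end{prop}

\begin{proof}
By homogeneity $g''p=s\nabla g$. Let $B$ be any product of Hessians of symbols of $S$. By \eqref{hess},
$$g''Bp=sB\nabla g.$$
By (N1), some $\ell$ of the vectors $Bp$ form a basis of $\h$ for $p$ near $p_0$. So $\nabla g$ satisfies a linear homogeneous system $d(\nabla g)=\Theta\,\nabla g$, where $\Theta$ is a matrix of one-forms holomorphic near $p_0$. (For the twisted periods of \cite{Du} this is the defining system.) As $\nabla g(p_0)=0$, we get $g=0$.

Suppose that $I\neq0$, and choose a representative $b\in\W_{s+1}$ of the smallest possible degree $d$. Since $g=0$, we have $d\leq s$. So every monomial of $\bar b$ contains $s+1-d\geq1$ derivatives. By \eqref{flow} and Lemma \ref{hopf}, $\bar b$ is a total derivative in $\pi$. Now
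$$0=\frac{\delta\bar b}{\delta p}=\sum_i\frac{\delta\bar b}{\delta P_i}\,\nabla P_i,$$
so all $\delta\bar b/\delta P_i$ vanish. Hence $\bar b$ is a total derivative in $\Po$ as well. Subtracting a total derivative from $b$ then lowers its degree, which is a contradiction.
\end{proof}

For $I\in\F_s$ with symbol $g$, put
$$\rho(I)=\bigl((\nabla P_i,\nabla g)(p_0)\bigr)_{i=1,\ldots,\ell}.$$
The $i$th entry is the value at $p_0$ of an invariant of degree $s+d_i-1$. It vanishes unless $h$ divides this degree. So $\rho$ maps $\F_s$ to $\C^{N_s}$. By Proposition \ref{rigid}, it is injective on the centralizer of $S$.

We call a graded commutative subalgebra $\ab\subset\F$ a \emph{hierarchy} if $\dim\ab_s=N_s$ for all $s$, and $\ab$ contains a set $S$ as in Proposition \ref{rigid}. Counting dimensions, we obtain the following.

\begin{cor}\label{max}
A hierarchy $\ab$ is the centralizer of $S$ in $\F$, and is therefore maximal commutative. For every $s$, the map $\rho:\ab_s\to\C^{N_s}$ is bijective.
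\end{cor}

Note that $\int L$ is central and $N_1=1$, so that $\ab_1=\C\int L$.

\section{Verma modules}\label{verma}

\begin{prop}\label{crit}
A hierarchy is complete on each component $M_n$ of each Verma module $M$.
\end{prop}

\begin{proof}
Let $M_{\leq d}$ be the span of the vectors $a^1_{n_1}\cdots a^r_{n_r}v$, where the degrees of $a^1,\ldots,a^r\in\W$ add up to at most $d$. By \eqref{comm} and \eqref{wick}, the modes of $a\in\W$ induce commuting operators on $\gr M$ that depend only on $\bar a$. By \eqref{comm} and \eqref{prod}, the assignment $\bar a\mapsto\bar a(x)$ respects $\pa$ and products.

The modes $W_{i,n}$ with $n\geq0$ send $v$ to $\C v=M_{\leq0}$. Hence they act by zero on $\gr M$. It follows that $\gr M$ is a quotient of the polynomial ring in $y_{i,n}=W_{i,-n}$, $n\geq1$. The two spaces have the same character, so
$$\gr M=\C[Y],\qquad Y=\Bigl\{\,y_i(x)=\sum_{n\geq1}y_{i,n}e^{nx},\quad i=1,\ldots,\ell\,\Bigr\}.$$
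An element of $\Po$ acts on $\gr M$ by substituting $y_i(x)$ for $P_i$.

The variable $y_{i,n}$ has depth $n$ and degree $d_i$. Therefore all monomials of depth $n$ have degree less than $nh$, with the single exception of $y_{\ell,1}^n$. So the projection
$$w:M_n\longrightarrow M_n/(M_n\cap M_{\leq nh-1})\simeq\C$$
is a linear functional. We show that $\ker w$ contains no non-zero $\ab$--stable subspace.

Let $\int a\in\ab_s$ have symbol $f$, with $s\geq2$. We have $[a_0,b_n]=(a_{(0)}b)_n$ and $a_0v\in\C v$. By \eqref{flow}, $a_0$ raises the filtration by at most $s-1$, and it induces on $\C[Y]$ the vector field
$$X_f\,y_i(x)=(X_fP_i)(x).$$
The same holds for $s=1$ if we first subtract from $a_0$ its eigenvalue on $v$.

We evaluate these vector fields at the point
$$y^0:\qquad y_\ell(x)=e^x,\qquad y_i(x)=0\quad(i<\ell).$$
This point is the image of $p(x)=e^{x/h}p_0$, and $X_fP_i=(\nabla P_i,\pa\nabla f)$. Hence at $y^0$ we have
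\begin{equation}\label{tangent}
X_f\,y_i(x)=\frac sh\,e^{(s+d_i-1)x/h}\,(\nabla P_i,\nabla f)(p_0).
\end{equation}
Attach to the coordinate $y_{i,n}$ the number $nh-d_i+1\geq1$. Exactly $N_s$ coordinates receive the number $s$. By \eqref{tangent}, the vector $X_f(y^0)$ points along these coordinates, and its components are $\frac sh\rho(\int a)$. Corollary \ref{max} now shows that \emph{every coordinate vector at $y^0$ is the value of one of the vector fields $X_f$}.

Let $V\subset M_n$ be a non-zero $\ab$--stable subspace. Then $\gr V$ is a non-zero space of polynomials, stable under all $X_f$. Take a non-zero element of $\gr V$ with the smallest order of vanishing at $y^0$. If this order were positive, a suitable $X_f$ would lower it. So $\gr V$ contains a polynomial which does not vanish at $y^0$.

Such a polynomial contains the monomial $y_{\ell,1}^n$. Therefore $\gr V$ has a non-zero component of degree $nh$, and $w(V)\neq0$.
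\end{proof}

\begin{rem}
The proof uses only the Hamiltonians of spins at most $nh$. For the Virasoro algebra, $X_f$ in spin $2r+1$ is proportional to $y(x)\mapsto\pa_x\bigl(y(x)^{r+1}\bigr)$. Its transpose is, up to a scalar, Lehn's operator of multiplication by the $r$th Chern character of the tautological bundle on the Hilbert scheme of $n$ points in $\C^2$ \cite{Le}. Thus for all $c$ and $\Delta$ the algebra of KdV charges at depth $n$ is a filtered deformation of the cohomology ring of this Hilbert scheme.\qed
\end{rem}

\section{The KdV hierarchies}\label{seckdv}

By Corollary \ref{max} and Proposition \ref{crit}, Theorem \ref{kdv} follows once we find a finite subset of $\ab^k$ with non-degenerate symbols. Conditions (N1) and (N2) are unchanged if the form on $\h$ is rescaled, so we check them with the standard form.

\subsection{The case of $\sw_r$}
For $r=2$ the space $\F_3$ is one-dimensional, so it equals $\ab^k_3$ at every level. Its symbol is proportional to $p^4$, and both conditions are clear.

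For $r\geq3$ the space $\F_2$ is one-dimensional, so it equals $\ab^k_2$ at every level. Write $p=(x_1,\ldots,x_r)$ with $\sum x_j=0$. The symbol is proportional to $f=\frac16\sum x_j^3$. The operator $f''$ is coordinatewise multiplication by $p$, followed by projection to $\h$.

The vector $p_0$ is proportional to $(\zeta^j)_j$, where $\zeta=e^{2\pi i/r}$. Repeated application of $f''(p_0)$ gives the vectors $(\zeta^{jt})_j$ for $t=1,\ldots,r-1$, up to scalars. These span $\h$, which proves (N1).

For (N2), let $p_1$ consist of the roots of $Q(z)=z^r-rz$. The eigenvalues of $f''(p_1)$ are the $r-1$ distinct roots $z$ of $Q'$. The corresponding eigenvectors are $e=\bigl(1/(z-x_j)\bigr)_j$, and
$$f'''(e,e,e)=\sum_j(z-x_j)^{-3}=\frac{Q'''(z)}{2Q(z)}\neq0.$$
This proves Theorem \ref{kdv} for $\sw_r$.

\subsection{General case}
We begin at $\nu=0$. Let $\La=e_1+\cdots+e_\ell+\la f_\theta$, and give $\g((\la^{-1}))$ the principal grading, in which $\deg\la=h$. The centralizer of $\La$ consists of semisimple elements \cite{Ko1}. It has a real homogeneous basis $\La_{\pm s}$, with $N_s$ elements in each degree $\pm s$. Below, the index $s$ is counted with these multiplicities.

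The densities of the mKdV Hamiltonians are the coefficients of $\La_{-s}$ obtained when $\pa+\La+p$ is brought into this centralizer by a gauge transformation \cite{DS,FF2}. Dropping all derivatives, we see that their symbols $f_s$ are real polynomials, and that $\La+p$ is conjugate to $\La+\sum f_s(p)\La_{-s}$. Extend the $P_i$ to invariant polynomials on $\g$. Then
\begin{equation}\label{inv}
P_i\Bigl(\La+\sum_sf_s(p)\La_{-s}\Bigr)=P_i(\La+p)=P_i(p)+\kappa\,\delta_{i,\ell}\,\la
\end{equation}
for a constant $\kappa$.

\begin{lem}\label{class}
Some finite subset of $\{f_s\}$ is non-degenerate.
\end{lem}

\begin{proof}
The constant term of \eqref{inv} in $\la$ expresses each $P_i$ as a polynomial in the $\ell$ functions $f_s$ with $s<h$. In particular, $f_1$ is a non-zero multiple of $(p,p)$. It also follows that the vectors $f_s''p=s\nabla f_s$ with $s<h$ form a basis of $\h$ at every regular $p$. This gives (N1).

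At a real regular point the $f_s''$ are commuting real symmetric operators with the cyclic vector $p$. So their joint spectrum is simple, and locally they have real analytic unit eigenvector fields $\epsilon_1,\ldots,\epsilon_\ell$ with $(p,\epsilon_i)\neq0$. It suffices to show that for each $i$ some $f_s'''(\epsilon_i,\epsilon_i,\epsilon_i)$ is not identically zero. Condition (N2) then holds for a generic combination of finitely many $f_s$ at a generic point.

Suppose that this fails for some $i$. Along an integral curve $\Gamma$ of $\epsilon_i$, the eigenvalue $v_s$ of $f_s''$ on $\epsilon_i$ is then constant for every $s$. The function $T=\frac12(\Gamma,\Gamma)$ is not constant, since $T'=(\Gamma,\epsilon_i)$. Moreover,
$$(f_s\circ\Gamma)'=(\nabla f_s,\epsilon_i)=\frac1s\,(f_s''\Gamma,\epsilon_i)=\frac{v_s}{s}\,T'.$$
So along $\Gamma$ we have $\La+\sum f_s\La_{-s}=A+TB$, where $A$ and $B$ do not depend on $T$. The leading term of $B$ is a non-zero multiple of $\La_{-1}$.

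By \eqref{inv}, the expression $P_\ell(A+TB)-\kappa\la$ does not depend on $\la$. Hence neither does its coefficient of $T^h$, which is $P_\ell(B)$. On the other hand, $\La_{-1}$ is semisimple and non-zero, and $P_i(\La_{-1})=0$ for $i<\ell$ by degree. Therefore $P_\ell(\La_{-1})$ is a non-zero multiple of $\la^{-1}$, and this term occurs in $P_\ell(B)$. This is a contradiction.
\end{proof}

Lift the finitely many classical Hamiltonians given by Lemma \ref{class} to elements of $\ab^k$ whose images in $\pi/\pa\pi$ are rational in $\nu$ and regular at $\nu=0$. Fix the point $p_1$ and the coefficients of the linear combination in (N2). Then (N1) and (N2) are Zariski open conditions on the symbols. They hold at $\nu=0$, and hence for all but finitely many $\nu$. This completes the proof of Theorem \ref{kdv}.

\section{The AKNS hierarchy}\label{secakns}

\subsection{The Hamiltonians}
Put $\nu=(k+2)^{-1}$. Let $\Wak_\la$ be the tensor product of the Fock module of a $\beta\gamma$--system with the Fock module of momentum $\la$ of a boson $b$. The screening operators are
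$$Q_1=\int\beta(z)V_{-\alpha}(z)\,dz,\qquad Q_0=\int\gamma(z)V_\alpha(z)\,dz,$$
and $H=\nu^{-1}b-2:\!\beta\gamma\!:$. The \emph{integrals of motion} are the classes in $K^k/\pa K^k$ which $Q_0$ maps to total derivatives.

We use three results of \cite{FF3}.
\begin{enumerate}
\item[(a)] For generic $\nu$, the map $Q_1:\Wak_0\to\Wak_{-\alpha}$ is surjective with kernel $V^k$ (Theorem 1 and Corollary 1).
\item[(b)] Substituting $Q_0,Q_1$ into the differentials of the BGG resolution of $U_q(\su)$, $q=e^{\pi i\nu}$, gives a complex with $C^0=\Wak_0$ and $C^j=\Wak_{j\alpha}\oplus\Wak_{-j\alpha}$. Its differential $\delta$ commutes with $\pa$ and with all $H_n$, and $\delta^0=Q_0+Q_1$ (Sections 6.1 and 7.1).
\item[(c)] As $\nu\to0$, the complex tends to the one computing the cohomology of $\n_+\subset\su$ with coefficients in $\C[N_+/H_+]$ tensored with the Fock space of $H$ (Propositions 3--5). Here $H_+$ is the group of $\h_+=\h\otimes t\C[t]$.
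\end{enumerate}

\begin{prop}\label{exist}
For generic $k$ the integrals of motion commute, and there is exactly one of each spin $s\geq1$, up to a scalar.
\end{prop}

\begin{proof}
Let $\Omega^\bullet\subset C^\bullet$ be the common kernel of the $H_n$ with $n\geq0$. By (c) and Shapiro's lemma, its cohomology at $\nu=0$ is $\bigwedge^\bullet\h_+^*$. We take this limit in the basis of monomials in the modes of $\nu^{1/2}\beta$, $\nu^{1/2}\gamma$ and $b$. This differs from the normalization of \cite{FF3} by rescaling the summands of the complex.

Give $\beta$ and $\gamma$ weight $\frac12$, and shift the weights on $C^j$ by $j^2/2$. Then $\delta$ preserves the weight, each weight component of the complex is finite-dimensional, and the class dual to $\h\otimes t^n$ has weight $n$.

Consider the automorphism
$$\tau:\qquad\beta\mapsto\gamma,\qquad\gamma\mapsto-\beta,\qquad b\mapsto-b.$$
It maps $\Wak_\la$ to $\Wak_{-\la}$ and sends $H\mapsto-H$, $Q_1\mapsto Q_0$, $Q_0\mapsto-Q_1$. The automorphism $e_1\mapsto e_0$, $e_0\mapsto-e_1$ of the quantum group lifts uniquely to the BGG resolution. So $\tau$, multiplied by a suitable scalar on each summand, is an automorphism of finite order of $\Omega^\bullet$. It commutes with $\pa$ and is regular at $\nu=0$.

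The exchange of $e_0$ and $e_1$ acts by $-1$ on $\h\otimes t^n$, and the additional sign contributes $(-1)^n$. Shapiro's isomorphism is given by restriction to $\h_+$ and evaluation at the base point, so it is equivariant. Hence at $\nu=0$,
\begin{equation}\label{parity}
\tau=(-1)^{n+j}\quad\text{on the $j$th cohomology in weight } n.
\end{equation}
Fix the weight and the eigenvalue of $\tau$. By \eqref{parity}, the cohomology at $\nu=0$ then lies in degrees of a single parity. For generic $\nu$ the cohomology can only drop, while the Euler characteristic stays the same. So nothing drops, and \eqref{parity} persists. Thus $H^0=\C$, and $H^1$ is one-dimensional in each weight $s\geq1$. By \eqref{parity}, $\pa$ acts by zero on $H^1$.

Let $Z\in\Omega^1$ represent the class of weight $s$. Then $\pa Z=\delta a$ for some $a\in\Omega^0$ of weight $s+1$. Conversely, if $\delta a=\pa Z$, then $Z$ is a cocycle, because $\pa$ is injective on $\Omega^j$ for $j>0$. Since $H^0=\C$, the cocycle $Z$ is exact if and only if $a$ is a total derivative. By (a), we may change $a$ by a total derivative so that $a\in K^k$. This identifies the integrals of motion of spin $s$ with $H^1$ in weight $s$.

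It follows that $\tau$ acts on them by $(-1)^{s+1}$. The commutator of integrals of spins $s$ and $s'$ is an integral of spin $s+s'$ on which $\tau$ acts by $(-1)^{s+s'}$. So it vanishes.
\end{proof}

\subsection{Reduction to $\mathfrak{gl}_2$}
We use Adamovi\'c's realization of $V^k$ \cite{Ad}. Take orthogonal bosons $H$ and $m$ with $(H,H)=2k$ and $(m,m)=-k/2$. Put $\xi=(H-2m)/k$, so that $(\xi,\xi)=0$. Let $\Pi$ be the vertex algebra generated by $H$, $m$ and $e^{\pm\xi}$. Let $\Vir$ be the universal Virasoro vertex algebra of central charge $c_k=1-6(k+1)^2/(k+2)$, with generator $T$. There is a conformal embedding $V^k\subset\Vir\otimes\Pi$ given by
\begin{equation}\label{adam}
E=e^\xi,\qquad H=H,\qquad F=\bigl((k+2)T-m_{(-1)}^2-(k+1)m_{(-2)}\bigr)e^{-\xi}.
\end{equation}

It maps $K^k$ into the algebra $\W$ generated by $T$ and $m$. Realize $T$ by a boson $j$ with $(j,j)=(k+2)/2$, so that the leading term of $T$ is $j^2/(k+2)$. Then $\W$ is an algebra of the kind described in Section \ref{loc}, for $\g=\mathfrak{gl}_2$. Here $P_1=m$, $P_2=j^2$, and $p_0$ is the point $(j,m)=(1,0)$.

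The induced map $K^k/\pa K^k\to\F$ is injective in positive spins. Indeed, $L_1\pa$ is invertible on $\W_s$ for $s\geq1$, its eigenvalues being of the form $(r+1)(2s-r)$ with $0\leq r\leq s$. It preserves $K^k_s$. So $\pa a\in K^k$ implies $a\in K^k$. Thus the AKNS Hamiltonians form a commutative subalgebra of $\F$ with one-dimensional components.

\begin{lem}\label{sym}
For $k\neq0,-2$ this subalgebra is a hierarchy.
\end{lem}

\begin{proof}
The algebra $K^k$ maps isomorphically onto the part of $H_0$--weight zero of $V^k/\sum_{n>0}H_{-n}V^k$. Hence the spin $2$ part of $K^k/\pa K^k$ is one-dimensional. It is spanned by the class corresponding to $E_{-2}F_{-1}1$, and this class must be the Hamiltonian of spin $2$.

To find its symbol we use \eqref{adam}, set $H=0$, and drop derivatives. The vector $E_{-2}F_{-1}1$ becomes the coefficient of $z$ in
$$\Bigl(j^2-m^2+\frac{2m}{z}+\frac k{z^2}\Bigr)e^{z\xi},\qquad\xi=-\frac{2m}k.$$
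This coefficient is $-\frac2{3k^2}f$, where
$$f=3k\,mj^2-(3k+4)\,m^3,\qquad
f''=3k\begin{pmatrix}(k+2)m&(k+2)j\\-kj&(3k+4)m\end{pmatrix}.$$
The vectors $p_0$ and $f''(p_0)p_0=(0,-3k^2)$ are independent, which gives (N1).

The eigenvectors of $f''$ are $e=(x,1)$, where
$$kj\,x^2-2(k+1)m\,x+(k+2)j=0.$$
For these we have $f'''(e,e,e)=6(3kx^2-3k-4)$. If $k\neq-1$, the two roots $x$ are distinct non-constant functions of $m/j$. If $k=-1$, then $x=\pm1$ and $f'''(e,e,e)=-24$. In both cases (N2) holds at a generic point.
\end{proof}

By Proposition \ref{crit}, the AKNS Hamiltonians are complete on the graded components of $M(c_k,\Delta)\otimes\pi_\mu$, for every $\Delta$ and every Fock module $\pi_\mu$ of $m$.

\subsection{Proof of Theorem \ref{akns}}
Let $\Pi_\la$ be the $\Pi$--module generated by $e^{-H/2+\la\xi}$, and put $R=M(c_k,\Delta)\otimes\Pi_\la$. Each $H_0$--eigenspace in the vacuum space of $R$ has the form $M(c_k,\Delta)\otimes\pi_\mu$. Completeness passes to stable subspaces, so it suffices to embed a given Verma module in some $R$.

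We may twist the module by the automorphism exchanging $E$ and $F$. Indeed, this automorphism preserves the Hamiltonians, since they form the centralizer of the one-dimensional spin $2$ part of $K^k/\pa K^k$.

The vector $v=v_\Delta\otimes e^{-H/2+\la\xi}$ is annihilated by all positive modes of the currents, and $H_0v=(2\la-k)v$. By \eqref{adam}, $F_0v$ is a fixed non-zero vector multiplied by $(k+2)\Delta$ plus a function of $\la$. So for any prescribed eigenvalue of $H_0$ we can choose $\la$ and $\Delta$ with $F_0v=0$. This gives a map from the twisted Verma module to $R$.

To see that the map is injective, filter $R$ by giving $e^{\pm\xi}$ and $\xi_{-n}$ degree $0$, $H_{-n}$ degree $1$, and $T_{-n}$ degree $2$. Write $H_-(z)=\sum_{n>0}H_{-n}z^n$, and define $T_-(z)$ in the same way. On $\gr R$ the currents $zE(z)$, $zH(z)$, $zF(z)$ act in degrees $0,1,2$, by multiplication by
$$\mathcal E(z)=e^\xi\exp\sum_{n>0}\frac{\xi_{-n}z^n}n,\qquad H_-(z),\qquad\frac{(k+2)T_-(z)-\frac14H_-(z)^2}{\mathcal E(z)}.$$
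By triangularity, the coefficients of $z^n$ in these series are algebraically independent, where $n\geq0$ for the first series and $n>0$ for the other two. Hence the PBW basis of the Verma module is mapped to linearly independent vectors.\qed

\section{Unitary representations}\label{secunit}

We now prove Theorem \ref{unit}. On a unitary module the adjoint of $a_n$ is $(a^*)_{-n}$, where $a\mapsto a^*$ is the composition of an antilinear automorphism of $\W$ with $(-1)^{L_0}$. For $\g=\sw_r$ the hierarchy is the centralizer of the line $\F_2$, or of $\F_3$ if $r=2$. It is therefore stable under $*$.

So the Hamiltonians are commuting normal operators, and they are diagonalizable. On a Verma module their joint eigenspaces are one-dimensional by Theorem \ref{kdv}. This proves (1). It also proves (2) for $\Delta>0$, because $M(c,\Delta)$ is then irreducible and unitary \cite{KR}.

It remains to treat the vacuum module. Completeness does not pass to quotients in general, so we need a further argument. Fix $c>1$ and the depth $n$, and put $\Delta=t$. We work over the ring of germs of real analytic functions of $t$ at $0$. The Hamiltonians may be chosen real. They are then symmetric for the Shapovalov form, which is positive definite for $t>0$.

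By the Kac formula \cite{KR}, the determinant of this form vanishes at $t=0$ to order $p(n-1)$, the number of partitions of $n-1$. At $t=0$ the radical contains the submodule generated by $L_{-1}v$, which has dimension $p(n-1)$ at depth $n$. Hence the elementary divisors of the form are $1$ and $t$.

The joint eigenvalues at $t=0$ are real, being limits of real ones. So $M(c,t)_n$ splits into an orthogonal sum of stable summands, each with a single joint eigenvalue at $t=0$. On one summand, choose a basis in which the form is $\operatorname{diag}(1_r,\,t\,1_{r'})$. Then $r$ is the multiplicity of this eigenvalue in $L(c,0)_n$, and we must show that $r\leq1$.

Subtract from each Hamiltonian $I$ its eigenvalue at $t=0$. It then has the block form
$$\begin{pmatrix}A_I&tB_I^{\mathsf T}\\B_I&D_I\end{pmatrix},$$
with $A_I$ and $D_I$ symmetric. The matrices $A_I(0)$ and $D_I(0)$ are real, symmetric and nilpotent, so they vanish. The joint eigenspace in $M(c,0)_n$ is therefore
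$$\bigcap_I\ker B_I(0)\ \oplus\ \C^{r'},$$
and it is one-dimensional by Theorem \ref{kdv}.

If $r'=0$, this says that $r=1$. Otherwise $r'=1$, and the row vectors $B_I(0)$ have no common kernel. The upper left block of the equation $[I,J]=0$ reads
$$[A_I,A_J]+t\,(B_I^{\mathsf T}B_J-B_J^{\mathsf T}B_I)=0.$$
Its first term is $O(t^2)$. Hence $B_I(0)^{\mathsf T}B_J(0)=B_J(0)^{\mathsf T}B_I(0)$, so the rows $B_I(0)$ are proportional to one another. Having no common kernel, they must have length $r\leq1$. This completes the proof of Theorem \ref{unit}.

\begin{cor}
The joint eigenvalues of the quantum KdV charges never cross in the region $c>1$, $\Delta>0$. Throughout this region, $M(c,\Delta)_n$ is a direct sum of $p(n)$ joint eigenlines, each depending real analytically on $(c,\Delta)$.
\end{cor}

\end{document}
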